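# Fine moduli of enriched double covers and the resolution of the Prym map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedman and Smith found that the Prym map does not extend over Beauville's compactification of the moduli of double covers. Explicit resolutions were known up to codimension four, and in genus four. We determine the minimal resolution in every genus. We describe the Delaunay cells of all degenerating Prym varieties by tilings of metric trees. We use this to identify the normalised graph of the Prym map with a fine moduli stack, defined by a condition on labelled dual graphs. Finally, we show that every normal projective toric variety is a birational image of a stratum in a fibre of the resolution.

## 1 Introduction

A connected étale double cover of a smooth curve of genus $g$ has a Prym variety, which is principally polarised of dimension $g-1$. This gives a rational map
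$$\mathrm{Pr}\colon \overline{\mathcal R}_g\dashrightarrow \overline A_{g-1}$$
from Beauville's stack of admissible double covers [Be] to the second Voronoi compactification. The analogous map for jacobians is a morphism, by work of Mumford and Namikawa [Na]. The Prym map is not: Friedman and Smith [FS] gave nodal covers whose limit Prym variety depends on the smoothing. Alexeev, Birkenhake and Hulek [ABH] and Vologodsky [V1] proved that these covers and their degenerations form the whole indeterminacy locus.

What must one remember about a smoothing in order to know the limit? General theory says that the minimal resolution is toroidal, and that its fan records how the Delaunay decomposition of a certain lattice varies with the edge lengths of the dual graph. The problem is to find this fan. Vologodsky [V2] studied it at certain points of the indeterminacy locus. Casalaina-Martin, Grushevsky, Hulek and Laza [CGHL] resolved the map up to codimension four. Recently Zakharov [Za] found the minimal resolution for $g=4$, using the tropical trigonal construction.

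Our model for an answer is the work of Biesel and Holmes [BH] on a similar problem for Néron models of jacobians. Their stack of enriched structures has a universal property, and is governed by an *alignment* condition on the labels of the dual graph. We find the corresponding condition for the Prym map. It is expressed in terms of maps from the dual graph to trees.

The first main result (Theorem 3.5) describes the Delaunay cells for all admissible covers and all edge lengths. Map the vertices of the graph to a metric tree without increasing distances, so that each edge determines a path. The vertices of a Delaunay cell correspond to ways of tiling the tree by these paths. The proof rests on two theorems of Edmonds and Johnson from matching theory.

The second main result is the resolution. An affine dependence between tilings gives a linear relation between edge lengths, and these relations determine the fan (Theorem 4.3). We call a logarithmic admissible cover *enriched* if the relations hold between its labels. Enriched covers have a fine moduli stack $\overline{\mathcal P}_g$, proper and birational over $\overline{\mathcal R}_g$ (Theorem 5.2). For a generically smooth family over a normal variety, the Prym map extends if and only if the family lifts to $\overline{\mathcal P}_g$ (Theorem 5.4). Thus $\overline{\mathcal P}_g$ is the normalisation of the graph of $\mathrm{Pr}$. In particular, one can resolve the map locally by blowing up one ideal with two generators for each elementary linear relation between distances in a tree (Corollary 5.5).

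The third main result shows that this complexity is unavoidable. Every linear relation between distances in a tree occurs for some cover, and the coefficients of the walls can be exponentially large in $g$. Moreover, every normal projective toric variety receives a birational morphism from a stratum of a fibre of $\overline{\mathcal P}_g\to\overline{\mathcal R}_g$ (Theorem 6.4).

### 1.1 Special case of Friedman–Smith covers

Suppose the covering curve has two components, both preserved by the involution, which meet in $m\ge2$ exchanged pairs of nodes. The lattice is
$$\Lambda=\Big\{x\in\mathbb Z^m:\sum x_e\text{ is even}\Big\},\qquad\text{with the form }\sum \ell_ex_e^2,$$
where $\ell_e$ is the order of vanishing of the $e$th smoothing parameter.

Send the two vertices to the ends of a segment of length $\min\ell_e$. Any single edge tiles this segment. We allow a shortest edge to be used with either sign, and each other edge with one chosen sign. This gives a set of signed unit vectors. Its translate by an integer vector of odd sum is the vertex set of a Delaunay cell.

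If $e$ and $f$ are both shortest, the four vectors $\pm1_e,\pm1_f$ are affinely dependent. They can lie in a common cell only while $\ell_e=\ell_f$. The fan therefore records which edges are shortest, and the resolution is the blowup of the locus where all $m$ parameters vanish.

### 1.2 What changes in the general case

If the involution exchanges some components, the lattice is cut out by linear equations as well as parity conditions. Delaunay decompositions do not usually restrict to linear subspaces. The key step (Lemma 3.4) is that here they do.

Segments are also no longer enough. A tree with three branches already gives a wall
$$\ell_{12}+\ell_{13}=\ell_{23}+2\ell_{14}$$
in genus seven (Example 4.5). So it does not suffice to compare lengths of edges, or even total lengths of sets of edges.

### 1.3 Table of notation

We work over $\mathbb C$, and $\overline A_{g-1}$ denotes the coarse space. Graphs may have loops and multiple edges. Log schemes are fine and saturated.

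| Symbol | Meaning |
|---|---|
| $\Gamma=(V,E)$ | the graph of an admissible cover (§2.1) |
| $\delta(U)$ | the edges with exactly one end in $U\subseteq V$ |
| $1_e,\ 1_P$ | indicator vectors of an edge and of a set of edges |
| $\lvert x\rvert$ | the coordinatewise absolute value of a vector |
| $\Lambda\subseteq\Lambda_0\subseteq\mathbb Z^E$ | the Prym lattice and the lattice of cycles modulo $2$ |
| $q_\ell$ | the form $\sum_e\ell_ex_e^2$ |
| $P_e,\ d_e$ | the path in a tree determined by $e$, and its length |
| $R(\ell)$ | the span of the tiling relations at $\ell$ |

# Part I. Delaunay cells of Prym lattices

## 2 Defining foldings and tilings

### 2.1 Admissible covers and their graphs

An *admissible double cover* of genus $g$ is a stable curve $\widetilde C$ of genus $2g-1$ with an involution $\iota$ whose only fixed points are nodes at which the branches are not exchanged. These form a smooth proper Deligne–Mumford stack $\overline{\mathcal R}_g$ with normal crossings boundary [Be, ACV]. Locally the boundary has one branch for each node of $\widetilde C/\iota$.

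Let $\widetilde\Gamma$ be the dual graph of $\widetilde C$ with its $\iota$-fixed edges contracted. We call $\Gamma=\widetilde\Gamma/\iota=(V,E)$ the *graph of the cover*. Each edge of $\Gamma$ has two preimages. A vertex is *free* if it has two preimages, and *fixed* if it has one.

Choose a lift $\tilde v$ of each vertex and an oriented lift $\tilde e$ of each edge. The *Prym lattice* is
$$\Lambda=\Big\{x\in\mathbb Z^E:\ \sum_e x_e(\tilde e-\iota\tilde e)\in(1-\iota)H_1(\widetilde\Gamma,\mathbb Z)\Big\}.$$
It is the character lattice of the toric part of the Prym variety [ABH, §1]. Write $t_e$ for the smoothing parameter of the pair of nodes over $e$. For a one-parameter smoothing with $\operatorname{ord}t_e=\ell_e$, the monodromy form on $\Lambda$ is $q_\ell$, up to a universal constant. The fixed nodes do not contribute. See [ABH, §3] and [CGHL, §4].

Define a $V\times E$ matrix $B$ as follows. If $v$ is fixed, $B_{ve}$ is the coefficient of $\tilde v$ in $\partial\tilde e$. If $v$ is free, it is that coefficient minus the coefficient of $\iota\tilde v$. Each end of $e$ contributes $\pm1$. Thus the absolute values in a column sum to $0$ or $2$, and $B$ reduces modulo $2$ to the incidence matrix of $\Gamma$. Put
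$$\Lambda_0=\{x\in\mathbb Z^E: Bx\equiv0 \bmod 2\}.$$
An element of $\Lambda_0$ has even sum over every cut $\delta(U)$.

**Lemma 2.1.** $\Lambda=\{x\in\Lambda_0:(Bx)_v=0\text{ for all free }v\}$.

*Proof.* Put $h=\sum x_e\tilde e$. The integral chains with the same image as $h$ under $1-\iota$ are the chains $h+(1+\iota)w$. So $x\in\Lambda$ if and only if $\partial h=-(1+\iota)\partial w$ for some $w$.

As $\widetilde\Gamma$ is connected, $\partial w$ runs over all $0$-chains of degree zero. The condition is therefore that $\partial h$ be $\iota$-invariant, with even coefficients at the fixed vertices. This is the assertion. ∎

**Lemma 2.2.** Every connected graph with $m\ge1$ edges is the graph of an admissible cover of genus $m+1$ with all vertices fixed.

*Proof.* For each vertex take $\mathbb P^1$, with $0$ glued to $\infty$ and with involution $z\mapsto-z$. For each edge choose general points $a,b$ on the components at its ends, and glue $a$ to $b$ and $-a$ to $-b$. The quotient has genus $\#V+(m-\#V+1)$. ∎

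### 2.2 Delaunay sets

Let $q$ be a positive definite form on a lattice $\Lambda$. A *Delaunay set* is the set of lattice points nearest to some point of $\Lambda_{\mathbb R}$. The convex hulls of these sets form the Delaunay decomposition. For the form $q_\ell$ with $\ell\in\mathbb R^E_{>0}$, the point may equally be taken anywhere in $\mathbb R^E$, by orthogonal projection.

We use the following standard properties of the second Voronoi fan; see [Na, §9].

**(V1)** The forms with the same Delaunay sets as $q$ make up the relative interior of a cone $\tau(q)$ of the fan. Its linear span consists of the forms which agree with an affine function on each Delaunay set of $q$. If $q\in\tau(q')$, the decomposition of $q'$ refines that of $q$.

**(V2)** For $x\in\Lambda_{\mathbb R}$, let $\hat q(x)$ be the least mean value of $q$ among finitely supported probability measures on $\Lambda$ with barycentre $x$. Every such measure supported on a Delaunay set attains the minimum. In particular, $\hat q(x)$ is linear in $q$ as long as the decomposition is constant.

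**(V3)** The fan is compatible with pulling back forms along surjections of lattices. It induces a finite subdivision of any cone generated by finitely many rational positive semidefinite forms.

### 2.3 Foldings and tilings

A *metric tree* is a finite tree, possibly a single vertex, with positive edge lengths. Let $\varphi$ be a map from $V$ to the vertices of a metric tree $\mathcal T$. For $e\in E$, write $P_e$ for the path between the images of the ends of $e$, and $d_e$ for its length.

**Definition 2.3.** Let $\ell\in\mathbb R^E_{>0}$. The pair $(\mathcal T,\varphi)$ is a *folding* of $(\Gamma,\ell)$ if $d_e\le\ell_e$ for all $e$. An edge is *taut* if $d_e=\ell_e$.

**Definition 2.4.** A *tiling* of a folding is a vector $\epsilon\in\{0,\pm1\}^E$ such that each edge of $\mathcal T$ lies in $P_e$ for exactly one $e$ with $\epsilon_e\ne0$. A non-empty set of tilings is *coherent* if

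1. the difference of any two of them lies in $\Lambda$;
2. every edge on which both values $+1$ and $-1$ occur is taut.

When $\mathcal T$ is a point, no edge is taut, and a coherent set lies in a unit cube. For jacobians all Delaunay cells are slices of unit cubes. The non-trivial trees account for the different behaviour of Prym varieties.

## 3 The structure of Delaunay sets

Throughout this section we fix $\ell\in\mathbb R_{>0}^E$.

### 3.1 Two theorems of Edmonds and Johnson

**Theorem 3.1** ([EJ1], [Sc, Chapter 36]). Let $M$ be an integer matrix in which the absolute values in each column sum to $0$ or $2$, and let $a\le b$ be integer vectors. For a set $U$ of rows, let $\delta_M(U)$ be the set of columns whose entries in $U$ have odd sum. The convex hull of the integer solutions of
$$M\xi=0,\qquad a\le\xi\le b$$
is defined by these conditions together with the inequalities
$$\sum_{j\in\delta_M(U)\setminus H}(\xi_j-a_j)+\sum_{j\in H}(b_j-\xi_j)\ \ge\ 1. \tag{1}$$
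Here $U$ is arbitrary, and $H$ runs over the subsets of $\delta_M(U)$ for which $\sum_{\delta_M(U)\setminus H}a_j+\sum_Hb_j$ is odd.

Let $T\subseteq V$ have even cardinality. A *$T$-join* is a set of edges whose vertices of odd degree are exactly those of $T$. A set $U\subseteq V$ is *$T$-odd* if $\#(U\cap T)$ is odd. In that case every $T$-join meets $\delta(U)$.

**Theorem 3.2** ([EJ2], [Sc, Chapter 29]). Let $w\in\mathbb R^E_{\ge0}$. The least $w$-weight of a $T$-join equals the maximum of $\sum_U\alpha_U$, taken over non-negative weights on the $T$-odd sets such that
$$\sum_{U:\,e\in\delta(U)}\alpha_U\le w_e\qquad\text{for all }e.$$
The maximum is attained by weights supported on a family of sets of which any two are nested or disjoint.

The last assertion is the usual uncrossing argument. Among the optimal weights, minimise $\sum\alpha_U\,\#U\,\#(V\setminus U)$. Suppose two sets $U,U'$ in the support divide $V$ into four non-empty parts. After complementing $U'$ if necessary, $U\cap U'$ and $U\cup U'$ are $T$-odd. Moving weight from $U,U'$ to these two sets preserves optimality and lowers the sum, a contradiction. Finally, complement the sets in the support so that they all avoid one chosen vertex.

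### 3.2 From tilings to Delaunay sets

**Lemma 3.3.** Fix a folding, a vector $n\in\mathbb Z^E$ and signs $s_e\in\{\pm1\}$. Let $D$ be the set of $x\in\Lambda$ such that $x-n$ is a tiling and $x_e-n_e\in\{0,s_e\}$ for every non-taut $e$. If $D$ is non-empty, it is a Delaunay set of $q_\ell$.

*Proof.* Put $y_e=n_e+s_e(1-d_e/\ell_e)/2$. For $x\in\Lambda$ and $k=x-n$ we have
$$q_\ell(x-y)-q_\ell(n-y)=\sum_e\big(\ell_ek_e^2-s_ek_e(\ell_e-d_e)\big)\ \ge\ \sum_e|k_e|d_e .$$
Equality holds exactly when all $|k_e|\le1$, and $k_e\in\{0,s_e\}$ for non-taut $e$.

For an edge $f$ of $\mathcal T$, the set $\{e:f\in P_e\}$ is a cut of $\Gamma$. Since $D$ is non-empty, $k$ differs from a tiling by an element of $\Lambda_0$. Hence $k$ has odd sum over this cut.

It follows that $\sum|k_e|d_e$ is at least the total length of $\mathcal T$. Equality holds exactly when $|k|$ has sum $1$ over each of these cuts. So $D$ is the set of points of $\Lambda$ nearest to $y$. ∎

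### 3.3 Forgetting the linear equations

**Lemma 3.4.** Every Delaunay set of $(\Lambda,q_\ell)$ is contained in a Delaunay set of $(\Lambda_0,q_\ell)$.

*Proof.* Let $D$ be the set of points of $\Lambda$ nearest to $y$. After a translation we may assume $0\in D$. The function
$$F(x)=\sum_e\ell_e(x_e^2-2y_ex_e)$$
is then non-negative on $\Lambda$ and vanishes on $D$.

**Step 1: Linearising.** Introduce variables $\xi_{e,j}$ for $e\in E$ and $j\in\{\pm1,\pm2\}$, and put
$$x(\xi)_e=\xi_{e,1}+\xi_{e,2}-\xi_{e,-1}-\xi_{e,-2},$$
$$G(\xi)=\sum_e\ell_e\big(\xi_{e,1}+\xi_{e,-1}+3\xi_{e,2}+3\xi_{e,-2}-2y_e\,x(\xi)_e\big).$$
Every $0/1$ vector $\xi$ satisfies $G(\xi)\ge F(x(\xi))$. Every integer vector in $[-2,2]^E$ equals $x(\xi)$ for some $0/1$ vector for which equality holds.

Let $Q_0$ be the convex hull of the $0/1$ vectors with $x(\xi)\in\Lambda_0$, and let $Q$ be the convex hull of those with $x(\xi)\in\Lambda$. Then $G\ge0$ on $Q$.

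**Step 2: Slicing.** We claim that
$$Q=\{\xi\in Q_0:(Bx(\xi))_v=0\text{ for all free }v\}. \tag{2}$$
The inclusion from left to right is clear. For the converse, add a variable $\zeta_v$ with $|\zeta_v|\le 4\#E$ for each fixed vertex. Consider the system
$$(Bx(\xi))_v=0\ \ (v\text{ free}),\qquad (Bx(\xi))_v+2\zeta_v=0\ \ (v\text{ fixed}),\qquad 0\le\xi\le1.$$
By Lemma 2.1, its integer solutions project to the vectors defining $Q$. Theorem 3.1 applies to this system.

The variables $\zeta_v$ do not occur in the inequalities (1), since their columns are even. Moreover (1) holds for every $0/1$ vector with $x(\xi)\in\Lambda_0$. Indeed, such a vector has even sum over $\delta_M(U)$, so the left side of (1) is non-negative and odd. Thus (1) holds on all of $Q_0$.

A point in the right side of (2), with the $\zeta_v$ that it determines, therefore satisfies every condition in Theorem 3.1. So it lies in $Q$.

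**Step 3: Moving the centre.** By (2) and linear programming duality, there are real numbers $\pi_v$ such that
$$G(\xi)+\sum_{v\text{ free}}\pi_v(Bx(\xi))_v\ge0\qquad\text{on }Q_0.$$
Define $y'$ by
$$F'(x):=F(x)+\sum_{v\text{ free}}\pi_v(Bx)_v=\sum_e\ell_e(x_e^2-2y'_ex_e).$$
By Step 1, $F'\ge0$ on $\Lambda_0\cap[-2,2]^E$. Applying this to $\pm2\cdot1_e$ gives $|y'_e|\le1$.

Now take any $x\in\Lambda_0$. Replace each even coordinate by $0$ and each odd coordinate by its sign. The result lies in $\Lambda_0\cap[-2,2]^E$, and no $|x_e-y'_e|$ has increased. Hence $F'\ge0$ on all of $\Lambda_0$. Since $F'=F=0$ on $D$, the points of $D$ are nearest points of $\Lambda_0$ to $y'$. ∎

### 3.4 From Delaunay sets to tilings

The lattice $\Lambda_0$ is obtained from the binary cycle code of $\Gamma$ by Construction A. The next proof begins with the standard reduction of its nearest point problem to decoding; cf. [CS, Chapter 20].

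**Theorem 3.5.** A non-empty subset of $\Lambda$ lies in a Delaunay set of $q_\ell$ if and only if it is an integer translate of a coherent set of tilings of some folding of $(\Gamma,\ell)$.

*Proof.* The "if" direction follows from Lemma 3.3, taking $s_e$ to be the sign used on $e$, if any, when $e$ is not taut.

For the converse, let $Z$ lie in a Delaunay set. By Lemma 3.4, its points are nearest points of $\Lambda_0$ to some $y$. Choose $n\in\mathbb Z^E$ with $|y_e-n_e|\le\frac12$, and put
$$w_e=\ell_e(1-2|y_e-n_e|)\in[0,\ell_e],\qquad T=\{v:(Bn)_v\text{ is odd}\}.$$
The set $T$ has even cardinality, because the columns of $B$ have even sum.

Let $x\in Z$ and $\epsilon=x-n$. As $2\mathbb Z^E\subseteq\Lambda_0$, each $x_e$ is nearest to $y_e$ among the integers of its parity. So $\epsilon_e\in\{0,\pm1\}$, and both signs can occur as $x$ varies only if $y_e=n_e$.

The support $J$ of $\epsilon$ is a $T$-join, of weight $w(J)=q_\ell(x-y)-q_\ell(n-y)$. The weight of every $T$-join is realised in this way by a point of $\Lambda_0$. Hence $J$ has minimum weight.

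Take optimal weights $\alpha$ as in Theorem 3.2, supported on a family $\mathcal S$ of nested or disjoint sets. Form a tree $\mathcal T$ on the vertex set $\mathcal S\cup\{V\}$ by joining each $U\in\mathcal S$ to the smallest member strictly containing it, with length $\alpha_U$. Send $v\in V$ to the smallest member containing $v$.

The edge of $\mathcal T$ belonging to $U$ lies in $P_e$ exactly when $e\in\delta(U)$. Thus $d_e\le w_e\le\ell_e$, and we have a folding, which does not depend on $x$. Moreover
$$w(J)\ \ge\ \sum_{e\in J}d_e\ =\ \sum_U\alpha_U\,\#(J\cap\delta(U))\ \ge\ \sum_U\alpha_U\ =\ w(J).$$
So $\epsilon$ is a tiling, and $d_e=w_e$ for $e\in J$. If both signs occur on $e$, then $d_e=w_e=\ell_e$. Hence $Z-n$ is coherent. ∎

The proof shows that it suffices to use the trees coming from families of nested or disjoint subsets of $V$. There are finitely many such families.

# Part II. Resolving the Prym map

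## 4 The Prym fan

Let $\Sigma_\Gamma$ be the subdivision of $\mathbb R^E_{\ge0}$ obtained by pulling back the second Voronoi fan along $\ell\mapsto q_\ell|_\Lambda$. It is finite by (V3). For $\ell\in\mathbb R^E_{>0}$, write $\sigma(\ell)$ for the cone containing $\ell$ in its relative interior. Every cone of $\Sigma_\Gamma$ is a face of some $\sigma(\ell)$.

**Definition 4.1.** Let $\epsilon^1,\dots,\epsilon^m$ be coherent tilings of a folding of $(\Gamma,\ell)$. Let $a_i$ be integers with $\sum a_i=0$ and $\sum a_i\epsilon^i=0$. We call
$$c=\sum_ia_i|\epsilon^i|\in\mathbb Z^E$$
a *tiling relation at $\ell$*. We write $R(\ell)$ for the real span of all tiling relations at $\ell$.

**Lemma 4.2.** A tiling relation $c$ is supported on taut edges, and satisfies $\sum_ec_e1_{P_e}=0$. In particular $c\cdot\ell=0$.

*Proof.* On a non-taut edge we have $|\epsilon^i_e|=s_e\epsilon^i_e$ for a sign independent of $i$, so $c_e=0$. The vector $\sum_e|\epsilon^i_e|1_{P_e}$ is the all-ones vector for each $i$, which gives the second assertion. Taking lengths, $c\cdot\ell=\sum c_ed_e=0$. ∎

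**Theorem 4.3.** The cone $\sigma(\ell)$ spans $R(\ell)^\perp$. It is the closure of the connected component containing $\ell$ of
$$\{\ell'\in\mathbb R^E_{>0}:R(\ell')=R(\ell)\}.$$

*Proof.* By (V1), a form $q_{\ell'}$ lies in the span of $\tau(q_\ell)$ if and only if $\sum a_iq_{\ell'}(x^i)=0$ for every integral affine dependence between points $x^i$ of a common Delaunay set of $q_\ell$.

By Theorem 3.5, such collections are exactly those of the form $x^i=n+\epsilon^i\in\Lambda$ with the $\epsilon^i$ coherent. Every coherent set occurs, on taking $n=-\epsilon^1$. For an affine dependence we have
$$\sum_ia_i(n_e+\epsilon^i_e)^2=\sum_ia_i|\epsilon^i_e|.$$
So the preimage of the span of $\tau(q_\ell)$ is $R(\ell)^\perp$.

Now $q_\ell$ is in the relative interior of $\tau(q_\ell)$, and $\ell$ is in the interior of the orthant. Hence the cone $\{\ell'\ge0:q_{\ell'}\in\tau(q_\ell)\}$ is a neighbourhood of $\ell$ in $R(\ell)^\perp$. This proves the first assertion.

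The set in the statement is therefore a disjoint union of convex open subsets of $R(\ell)^\perp$, one for each cone $\sigma(\ell')$ with that span. The second assertion follows. ∎

In particular, we can list the walls inside $\mathbb R^E_{>0}$. Choose a map from $V$ to a combinatorial tree, and a set of tilings with differences in $\Lambda$ which gives a non-zero vector $c$ as in Definition 4.1. Let the metric on the tree vary, and take all $\ell$ with $\ell_e\ge d_e$, with equality on the edges carrying both signs. The union of these finitely many sets is the union of the walls.

**Corollary 4.4.** Let $\kappa\subseteq\mathbb R^E_{\ge0}$ be a polyhedral cone whose relative interior $\kappa^\circ$ lies in $\mathbb R^E_{>0}$. Then $\kappa$ lies in a cone of $\Sigma_\Gamma$ if and only if $R(\ell)\perp\kappa$ for all $\ell\in\kappa^\circ$.

*Proof.* If $\kappa$ lies in a cone, the smallest such cone is $\sigma(\ell)$ for every $\ell\in\kappa^\circ$. So $R(\ell)\perp\kappa$.

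Conversely, if $R(\ell)\perp\kappa$, the relative interior of $\sigma(\ell)$ contains a neighbourhood of $\ell$ in $\kappa$. Thus $\sigma(\ell)$ is locally constant, and hence constant, on $\kappa^\circ$. ∎

**Example 4.5.** Let $\Gamma$ be the complete graph on four fixed vertices $1,2,3,4$. It occurs in genus seven. Fold it onto a star with centre $4$, choosing lengths for which $12,13,23,14$ are taut. The eight tilings
$$\pm1_{12}+1_{34},\qquad\pm1_{13}+1_{24},\qquad\pm1_{14}+1_{24}+1_{34},\qquad\pm(1_{23}+1_{14})$$
are coherent. Give the first four the coefficient $1$ and the last four the coefficient $-1$. The resulting relation is $2(1_{12}+1_{13}-1_{23}-2\cdot1_{14})$, which gives the wall mentioned in §1.2.

## 5 The stack of enriched double covers

### 5.1 Defining enriched double covers

Give $\overline{\mathcal R}_g$ the log structure of its boundary, and let $S\to\overline{\mathcal R}_g$ be a morphism from a log scheme. At a geometric point $s$ we have a graph $\Gamma_s$. Its edges carry non-zero labels $\lambda_e\in\overline M_{S,s}$, the classes of the $t_e$. A homomorphism $u\colon\overline M_{S,s}\to\mathbb R_{\ge0}$ with $u^{-1}(0)=\{0\}$ turns the labels into positive lengths $u(\lambda)$.

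**Definition 5.1.** The cover over $S$ is *enriched* if, for all such $s$ and $u$, every tiling relation $c$ at $u(\lambda)$ satisfies
$$\sum_ec_e\lambda_e=0\quad\text{in }\overline M^{\rm gp}_{S,s}.$$
We write $\overline{\mathcal P}_g$ for the stack of enriched double covers over log schemes.

For the general device of describing a modification by a condition on log structures, see for example [RSW].

### 5.2 Representability

Let $p\in\overline{\mathcal R}_g$ have graph $\Gamma$. Choose an étale neighbourhood $\mathcal U$ of $p$ on which the $t_e$ define a smooth map $\mathcal U\to\mathbb A^E$. Shrink it so that the graph at each point arises by contracting the edges whose parameters are units. Write $X(\Sigma_\Gamma)\to\mathbb A^E$ for the toric modification defined by $\Sigma_\Gamma$.

**Theorem 5.2.** The stack $\overline{\mathcal P}_g$ is represented by a normal, log smooth Deligne–Mumford stack. The map $\overline{\mathcal P}_g\to\overline{\mathcal R}_g$ is representable and proper, and is an isomorphism over $\mathcal R_g$. Over $\mathcal U$ it is $\mathcal U\times_{\mathbb A^E}X(\Sigma_\Gamma)$.

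*Proof.* First we check compatibility with smoothing. Let $\Gamma'$ be the graph at another point of $\mathcal U$, with edge set $E'\subseteq E$. Contraction is surjective on $H_1$, so the coordinate projection $\Lambda\to\Lambda'$ is surjective. By (V3), $\Sigma_{\Gamma'}$ is the restriction of $\Sigma_\Gamma$ to the face $\mathbb R^{E'}_{\ge0}$.

Given $S\to\mathcal U$ and a geometric point $s$, put
$$\kappa_s=\{u(\lambda):u\in\operatorname{Hom}(\overline M_{S,s},\mathbb R_{\ge0})\}.$$
Its relative interior consists of the $u(\lambda)$ with $u^{-1}(0)=\{0\}$. Since $\overline M_{S,s}$ is sharp, fine and saturated, the equation $\sum c_e\lambda_e=0$ is equivalent to $c\perp\kappa_s$.

By Corollary 4.4 and the first paragraph, the cover is enriched if and only if every $\kappa_s$ lies in a cone of $\Sigma_\Gamma$. This is the subfunctor of $\mathcal U$ represented by the log modification $\mathcal U\times_{\mathbb A^E}X(\Sigma_\Gamma)$.

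The local models represent restrictions of a single subfunctor, so they glue. The remaining assertions hold for toric modifications and are étale local. ∎

By Theorem 4.3, the fibre over $p$ is a union of tori
$$\operatorname{Hom}(R(\ell)\cap\mathbb Z^E,\mathbb C^*),$$
one for each cone $\sigma(\ell)$. A smoothing with orders $\ell$ determines the point given by the limits of the monomials $\prod t_e^{c_e}$, for $c\in R(\ell)\cap\mathbb Z^E$. The cone and these limits are what an enriched cover remembers of its smoothing.

### 5.3 The universal property

Let $S$ be a normal variety. We call $S\to\overline{\mathcal R}_g$ *non-degenerate* if the generic point maps to $\mathcal R_g$. Work étale locally at a point $s$, so that the $t_e$ are functions on $S$. For each prime divisor $\Delta$ through $s$, put $\ell(\Delta)=(\operatorname{ord}_\Delta t_e)_e$.

We use the standard extension criterion for toroidal compactifications ([AMRT, III.7], [FC, IV.5.7]; see [CGHL, §§2, 4] for the case of Prym varieties). With the monodromy forms of §2.1, it reads as follows.

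**Proposition 5.3.** The rational map $S\dashrightarrow\overline A_{g-1}$ is regular at $s$ if and only if the forms $q_{\ell(\Delta)}$ lie in a common cone of the second Voronoi fan.

**Theorem 5.4.** For every $g\ge2$, the Prym map extends to a morphism $\overline{\mathcal P}_g\to\overline A_{g-1}$. For a non-degenerate $S\to\overline{\mathcal R}_g$, the following are equivalent:

1. the Prym map extends to $S$;
2. $S\to\overline{\mathcal R}_g$ factors through the underlying stack of $\overline{\mathcal P}_g$.

The factorisation is unique. In particular, $\overline{\mathcal P}_g$ is the normalisation of the graph of $\mathrm{Pr}$.

*Proof.* Uniqueness holds because $\overline{\mathcal P}_g\to\overline{\mathcal R}_g$ is representable, separated, and an isomorphism over $\mathcal R_g$. Both conditions may therefore be checked étale locally at a point $s$.

By Theorem 5.2, condition (2) says that for some cone $\sigma\in\Sigma_\Gamma$, every monomial $t^c$ with $c\in\sigma^\vee\cap\mathbb Z^E$ is regular at $s$. As $S$ is normal, this means that $c\cdot\ell(\Delta)\ge0$ for all such $c$ and all $\Delta$. In other words, all the $\ell(\Delta)$ lie in $\sigma$. By Proposition 5.3 this is condition (1).

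Applying the equivalence to étale charts of $\overline{\mathcal P}_g$ gives the extension, and hence a map to the normalised graph. Applying it to charts of the normalised graph gives a map back. These maps are mutually inverse, since they are so over $\mathcal R_g$. ∎

### 5.4 An explicit blowup

If minimality is not required, one can forget both the tilings and the involution. For each map from $V$ to a tree, consider the non-zero solutions of $\sum c_e1_{P_e}=0$. Call the primitive integral solutions of minimal support *elementary tree relations*. They are finite in number, since the equations are indexed by cuts of $\Gamma$. For paths between leaves, these dependences were studied by Dress, Huber and Steel [DHS].

Write $c^+$ and $c^-$ for the positive and negative parts of $c$.

**Corollary 5.5.** The Prym map extends to the normalised blowup of $\mathcal U$ along
$$\prod_c\big(t^{c^+},t^{c^-}\big),$$
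where $c$ runs over the elementary tree relations of $\Gamma$.

*Proof.* The fan of this blowup is cut out by the hyperplanes $c^\perp$. Let $\ell$ be interior to one of its maximal cones.

Suppose there is a non-zero tiling relation at $\ell$. By Lemma 4.2, the paths of the taut edges of its folding are linearly dependent. A minimal dependence between them is an elementary tree relation $c$ with $c\cdot\ell=\sum c_ed_e=0$, contrary to the choice of $\ell$.

Thus $R(\ell)=0$, and Corollary 4.4 shows that the fan refines $\Sigma_\Gamma$. ∎

## 6 Universality of the fibres

### 6.1 Realising all tree relations

**Situation 6.1.** Let $\mathcal T$ be a tree and $(P_e)_{e\in A}$ a non-empty finite family of non-trivial paths in it. Put
$$L=\Big\{c\in\mathbb R^A:\sum_ec_e1_{P_e}=0\Big\}.$$
Form $\Gamma$ from $\mathcal T$ by adding an edge $e$ between the ends of each $P_e$, and declare all vertices fixed. This is the graph of an admissible cover by Lemma 2.2, and $\Lambda=\Lambda_0$. We view $L$ as a subspace of $\mathbb R^E$.

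For the edges $f$ of $\mathcal T$, choose numbers $0<d_f<\ell_f$ which are together linearly independent over $\mathbb Q$. For $e\in A$ put $\ell_e=\sum_{f\in P_e}d_f$. The identity on vertices is then a folding onto $(\mathcal T,d)$, whose taut edges are those of $A$.

Let $\epsilon^0$ be the indicator vector of the edges of $\mathcal T$, and put
$$\epsilon^{e,\pm}=\epsilon^0-1_{P_e}\pm1_e\qquad(e\in A).$$
Together with $\epsilon^0$, these form a coherent set of tilings.

**Proposition 6.2.** In Situation 6.1 we have $R(\ell)=L$.

*Proof.* Let $c\in L$ be integral. Give each $\epsilon^{e,\pm}$ the coefficient $c_e$, and give $\epsilon^0$ the coefficient $-2\sum c_e$. This is an affine dependence, with tiling relation $2c$. So $L\subseteq R(\ell)$.

Conversely, a tiling relation is an integer vector orthogonal to $\ell$. By the linear independence of the $d_f$ and $\ell_f$, every such vector lies in $L$. ∎

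### 6.2 Encoding linear equations

**Lemma 6.3.** Let $(m_{hi})$ be a $p\times k$ integer matrix with kernel $K\subseteq\mathbb R^k$. There are $\mathcal T$ and $A$ as in Situation 6.1, and an isomorphism $K\to L$, $v\mapsto c(v)$, with the following properties.

1. Each coordinate of $c(v)$ is one of the $\pm v_i$, and all of these occur. In particular the isomorphism identifies the integer points.
2. The graph $\Gamma$ has $O(p+k+\sum|m_{hi}|)$ edges.

*Proof.* For each $i$, take leaves $a_{i,j}$ indexed by $j\in\mathbb Z/N_i$, where $N_i\ge4$ is even. Let $e_{i,j}$ be the path from $a_{i,j}$ to $a_{i,j+1}$ in the tree built below.

For each row $h$, reserve $|m_{hi}|$ indices $j$ such that $(-1)^j$ is the sign of $m_{hi}$. Arrange that, for fixed $i$, all reserved indices are at cyclic distance at least $3$ from each other. This is possible with $N_i=O(1+\sum_h|m_{hi}|)$.

The tree has a root $o$, joined to one vertex $u_h$ for each row. If $(i,j)$ is reserved for $h$, join $a_{i,j}$ and $a_{i,j+1}$ to $u_h$. Join the remaining leaves to $o$.

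The edge at the leaf $a_{i,j}$ lies only on $e_{i,j-1}$ and $e_{i,j}$. The equations from these edges therefore say that $c_{i,j}=(-1)^jv_i$ for some $v\in\mathbb R^k$.

The edge $ou_h$ lies exactly on the paths $e_{i,j\pm1}$ with $(i,j)$ reserved for $h$. Its equation is $-2\sum_im_{hi}v_i=0$. ∎

Take the equations $v_{i+1}=2v_i$ for $1\le i<k$. Then $L$ is a line, so $\sigma(\ell)$ is a wall. This wall occurs in genus $O(k)$, and its primitive equation has both $1$ and $2^{k-1}$ among its coefficients. In the same way, any finite list of integers occurs among the coefficients of a single wall.

### 6.3 Toric varieties in the fibres

**Theorem 6.4.** Let $Y$ be a normal projective toric variety. For all sufficiently large $g$, some fibre of $\overline{\mathcal P}_g\to\overline{\mathcal R}_g$ contains a torus orbit closure $Y'$ with a birational toric morphism $Y'\to Y$.

*Proof.* We may assume $r=\dim Y\ge1$.

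**Step 1: Choosing the cover.** The fan of $Y$ is the normal fan of a polytope
$$\Pi=\{v\in\mathbb R^r:\gamma_i(v)\ge-b_i\text{ for }1\le i\le k\},$$
where the $\gamma_i$ are integral linear forms and $b_i>0$. Adding redundant inequalities, we may assume $\gamma_i(v)=v_i$ for $i\le r$.

Apply Lemma 6.3 to the equations $v_i=\gamma_i(v_1,\dots,v_r)$ for $i>r$. This identifies $\mathbb Z^r$ with $L\cap\mathbb Z^E$, and we view $\Pi$ inside $L$. Attaching further leaves to $\mathcal T$ does not change $L$, so we can reach any sufficiently large genus.

Take $\ell$ as in Situation 6.1. Let $Y'$ be the orbit closure belonging to $\sigma(\ell)$. It lies in the fibre because $\ell$ is positive. By Theorem 4.3 and Proposition 6.2, its character lattice is $L\cap\mathbb Z^E$. It remains to prove that
$$\psi(\ell')=\min_{c\in\Pi}\ell'\cdot c$$
is linear on every cone of $\Sigma_\Gamma$ containing $\sigma(\ell)$. The fan of $Y'$ then refines that of $Y$.

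**Step 2: Finding $\Pi$ among measures on a Delaunay set.** Each coordinate on $L$ indexed by $A$ is some $\pm\gamma_i$. Set $\beta_e=b_i$ for the coordinates $+\gamma_i$, and take $\beta_e$ large for the others. Then
$$\Pi=\{c\in L:\beta+c\ge0\}.$$
Choose $\eta>0$ with $\eta\sum_{e\in A}(\beta_e+c_e)\le1$ for all $c\in\Pi$, and put
$$\bar\epsilon=\epsilon^0-\eta\sum_{e\in A}\beta_e1_{P_e}.$$

Let $D$ be the Delaunay set given by Lemma 3.3, with $n=-\epsilon^0$ and all $s_e=1$. Consider a probability measure on $D-n$ with barycentre $\bar\epsilon$. For $e\in A$, let $z_e$ be the mean of $|\epsilon_e|$.

Every $\epsilon\in D-n$ is a tiling with $\epsilon_f\ge0$ on the edges $f$ of $\mathcal T$. Hence
$$\epsilon_f+\sum_{e\in A:\,f\in P_e}|\epsilon_e|=1.$$
Taking means gives $z-\eta\beta\in L$. Since $z\ge0$, we obtain $z\in\eta(\beta+\Pi)$.

Conversely, every $z\in\eta(\beta+\Pi)$ occurs: put mass $z_e/2$ on each of $\epsilon^{e,\pm}$, and the remaining mass on $\epsilon^0$.

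**Step 3: Linearity.** Let $\sigma'\supseteq\sigma(\ell)$ be a cone, and let $\ell'$ be in its relative interior. By (V1), the Delaunay decomposition of $q_{\ell'}$ refines that of $q_\ell$. So by (V2), the value $\hat q_{\ell'}(n+\bar\epsilon)$ can be computed using measures supported on $D$.

For such a measure, the mean of $x_e^2=(n_e+\epsilon_e)^2$ is $n_e^2+2n_e\bar\epsilon_e$ plus the mean of $|\epsilon_e|$. The latter mean is $\bar\epsilon_e$ on the edges of $\mathcal T$, and is $z_e$ on $A$. By Step 2,
$$\hat q_{\ell'}(n+\bar\epsilon)=(\text{a linear function of }\ell')+\eta\,\psi(\ell').$$
The left side is linear on the relative interior of $\sigma'$, again by (V2). By continuity, $\psi$ is linear on $\sigma'$. ∎

## 7 Comparison to enriched structures

Let $S\to\overline{\mathcal R}_g$ be non-degenerate, and suppose that $\widetilde C/S$ carries an enriched structure in the sense of [BH]. Biesel and Holmes show that the labels are then constant on each circuit-connected component of the dual graph of $\widetilde C$.

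The first homology of that graph is a direct sum over these components. So $\Lambda$ is an orthogonal direct sum over their $\iota$-orbits, and on each summand the forms $q_{\ell(\Delta)}$ are multiples of a single form. Rescaling orthogonal summands does not change the Delaunay sets. Hence the $q_{\ell(\Delta)}$ lie in a common cone, and $S$ lifts to $\overline{\mathcal P}_g$.

Thus the Prym map extends whenever the covering curve has an enriched structure. Example 4.5 shows that this does not persist on a compactification which only orders the labels. Theorem 6.4 shows that, as $g$ grows, arbitrary toric geometry must appear in the fibres of any proper resolution.

## References

[ABH] V. Alexeev, Ch. Birkenhake, K. Hulek, Degenerations of Prym varieties, *J. Reine Angew. Math.* 553 (2002).

[ACV] D. Abramovich, A. Corti, A. Vistoli, Twisted bundles and admissible covers, *Comm. Algebra* 31 (2003).

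[AMRT] A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, *Smooth Compactifications of Locally Symmetric Varieties*, 2nd ed., Cambridge, 2010.

[Be] A. Beauville, Prym varieties and the Schottky problem, *Invent. Math.* 41 (1977).

[BH] O. Biesel, D. Holmes, Fine compactified moduli of enriched structures on stable curves, arXiv preprint, 2016.

[CGHL] S. Casalaina-Martin, S. Grushevsky, K. Hulek, R. Laza, Extending the Prym map to toroidal compactifications of the moduli space of abelian varieties (with an appendix by M. Dutour Sikirić), *J. Eur. Math. Soc.* 19 (2017).

[CS] J. H. Conway, N. J. A. Sloane, *Sphere Packings, Lattices and Groups*, 3rd ed., Springer, 1999.

[DHS] A. Dress, K. Huber, M. Steel, A matroid associated with a phylogenetic tree, arXiv:1307.7287.

[EJ1] J. Edmonds, E. L. Johnson, Matching: a well-solved class of integer linear programs, in *Combinatorial Structures and their Applications*, Gordon and Breach, 1970.

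[EJ2] J. Edmonds, E. L. Johnson, Matching, Euler tours and the Chinese postman, *Math. Programming* 5 (1973).

[FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.

[FS] R. Friedman, R. Smith, Degenerations of Prym varieties and intersections of three quadrics, *Invent. Math.* 85 (1986); see also the preprint version discussed in [ABH].

[Na] Y. Namikawa, *Toroidal Compactification of Siegel Spaces*, Lecture Notes in Math. 812, Springer, 1980.

[RSW] D. Ranganathan, K. Santos-Parker, J. Wise, Moduli of stable maps in genus one and logarithmic geometry, I, *Geom. Topol.* 23 (2019).

[Sc] A. Schrijver, *Combinatorial Optimization: Polyhedra and Efficiency*, Springer, 2003.

[V1] V. Vologodsky, The locus of indeterminacy of the Prym map, *J. Reine Angew. Math.* 553 (2002).

[V2] V. Vologodsky, On fibers of the toric resolution of the extended Prym map, *Proc. Amer. Math. Soc.* 132 (2004).

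[Za] D. Zakharov, Resolution of the Prym map in genus 4, arXiv:2607.18134.
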